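\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Scal}{Scal}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Most polytopes are not Thurston polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent For a compact orientable $3$-manifold with empty or toroidal boundary, the dual unit ball of the Thurston norm is a symmetric lattice polytope whose vertices are congruent modulo $2$. In dimension two, Thurston realised every such polygon.

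\noindent We show that in each dimension $n\ge 13$ almost no such polytope is realised, by a link complement or by any other $3$-manifold. This remains true if one may dilate the polytope by any integer up to a power of its diameter. The reason is a structure theorem: norm-minimizing surfaces for any finite set of classes of norm at most $\Lambda$ fit in one submanifold whose simplicial volume is bounded by a fixed polynomial in $\Lambda$ and in the size of a homology basis. Its proof transfers the cut-covering lemma of graph theory to $3$-manifolds, using $L^2$-homology and Perelman's volume estimate.
\end{abstract}

\section{Introduction}
The Thurston norm \cite{norm} of a compact oriented $3$-manifold $M$ records the least complexity of an embedded surface in each class of $H_2(M,\partial M;\Z)$. It is the support function of a lattice polytope, the dual unit ball, which is symmetric about the origin. When $\partial M$ is empty or consists of tori, all its vertices lie in one coset of $2\Z^n$. We call an $n$-dimensional symmetric lattice polytope with this property \emph{admissible}, and we call the coset its \emph{parity}.

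The realisation problem asks which polytopes occur. Thurston proved that every admissible polygon does \cite{norm}. Sane \cite{sane} realised families in higher dimension using intersection norms on surfaces, and recorded the question of whether admissibility is sufficient in general. Polygons with arbitrarily many sides arise from tunnel number-one manifolds \cite{tunnel}. Cigna \cite{cigna} showed that the polygon of a $2$-bridge link has at most eight sides, obtained any even number of sides from satellite links, and drew attention to the realisation problem for link complements. He later determined the norms of graph manifolds, up to a rational change of basis \cite{cigna2}.

\bigskip

In this article we show that in high dimension a typical admissible polytope is far from being realised. We use a generous definition: a \emph{Thurston polytope} in $\R^n$ is the dual ball of the pullback of the Thurston norm under any homomorphism $\Z^n\to H_2(M,\partial M;\Z)$, for any compact oriented $M$. This includes all link complements, in all bases. Let $B_\rho\subset\R^n$ be the Euclidean ball of radius $\rho$ about the origin. Our main result is the following.

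\bigskip

\noindent\textbf{Theorem \ref{thm: main}.} \textit{Let $n\ge 13$. There are $c_n,C_n>0$ such that, for all large $\rho$:
\begin{enumerate}
\item $B_\rho$ contains at most $\exp(C_n\rho^{3n/4+1}\log\rho)$ Thurston polytopes of dimension $n$, and at least $\exp(c_n\rho^{n-2})$ admissible polytopes of each parity.
\item Among the admissible polytopes $P\subset B_\rho$ of a given parity, the proportion for which $kP$ is a Thurston polytope for some integer $1\le k\le\rho^{(2n-25)/14}$ is at most $\exp(-c_n\rho^{n-2})$.
\end{enumerate}}

\bigskip

In particular, no dilation factor depending only on $n$ makes all admissible polytopes realisable. The obstruction is not caused by surfaces of small genus: it applies to norms that are arbitrarily large on every nonzero integral class (Remark \ref{rem: large}). When $n$ grows, almost every symmetric polytope with vertices in $\{\pm1\}^n$ stays unrealisable under all dilations up to $2^{n/8}$ (Corollary \ref{cor: cube}).

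These statements follow from a bound on the amount of information in a Thurston norm. In the next two theorems $C$ is an absolute constant, $\Phi\subset\Z^n$ is any finite set containing the standard basis $e_1,\dots,e_n$, and $\max(2,n)\le R\le\Lambda$ are integers. A seminorm $x$ on $\R^n$ is \emph{$(R,\Lambda)$-bounded} if $\sum_i x(e_i)\le R$ and $x\le\Lambda$ on $\Phi$.

\bigskip

\noindent\textbf{Theorem \ref{thm: count}.} \textit{The $(R,\Lambda)$-bounded Thurston seminorms on $\R^n$ have at most $\exp\big(CR^4\Lambda^3\log(\Lambda|\Phi|)\big)$ distinct restrictions to $\Phi$.}

\bigskip

The exponents do not depend on $n$, and $\Phi$ enters only through its logarithm. This reflects the fact that the norm-minimizing surfaces of many classes can be made to share their pieces. In a $2$-bridge link complement, they can all be assembled from four surfaces \cite{cigna}. In general we prove the following.

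\bigskip

\noindent\textbf{Theorem \ref{thm: carrier}.} \textit{Let $M$ be closed and irreducible, and let $a_1,\dots,a_n\in H^1(M;\Z)$ define an $(R,\Lambda)$-bounded seminorm. There is a compact submanifold $Y\subset M$ that contains a norm-minimizing surface dual to $\sum_i\phi_ia_i$ for every $\phi\in\Phi$, and whose double has simplicial volume at most $CR^4\Lambda^2$.}

\bigskip

The model for this theorem is the cut-covering lemma of Kratsch and Wahlstr\"om \cite{kw}: in a graph with $k$ terminals, some set of $O(k^3)$ vertices contains a minimum cut for every pair of sets of terminals. We borrow their tensor product argument, which goes back to Lov\'asz \cite{lovasz}. The role of Menger's theorem is played by Herrmann's characterisation of taut sutured manifolds \cite{herrmann}. The inequality we deduce from it, Proposition \ref{prop: cut}, is analogous to Jaikin-Zapirain's theorem on compressed subgroups of free groups \cite{jaikin}. Two difficulties have no counterpart for graphs. Homology cannot tell whether a surface can be moved off a handlebody, and forbidding a region changes the geometry of the surfaces that remain. We treat the first in Theorem \ref{thm: cover}, and the second by choosing $Y$ of least volume.

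The proof counts polytopes and does not exhibit a particular one. It says nothing about dimensions $3\le n\le 12$, and it does not exclude realisation after larger dilations.

\bigskip

\noindent\textbf{Structure of the paper.} Section \ref{sec: prelim} collects what we need about the Thurston norm, $L^2$-Betti numbers and volume. Section \ref{sec: unavoidable} proves the topological covering theorem. In Section \ref{sec: carriers} we combine it with hyperbolic geometry to prove Theorem \ref{thm: carrier}. In Section \ref{sec: counting} we count norms and polytopes.

\section{Preliminaries}\label{sec: prelim}
Manifolds are oriented and may be disconnected. Irreducibility and $\pi_1$-injectivity are meant componentwise. For a compact surface or $3$-manifold $A$, let $\chi_-(A)$ be the sum of $\max(0,-\chi)$ over its components. We write $N(\cdot)$ for a regular neighbourhood and $DA$ for the double of $A$ along its boundary, so a closed component of $A$ appears twice in $DA$. The letters $c,C$ denote positive absolute constants that may change from line to line.

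\subsection{Thurston norm}
For a compact $3$-manifold $M$ and $a\in H^1(M;\Z)\cong H_2(M,\partial M;\Z)$, let $x_M(a)$ be the least value of $\chi_-$ on a properly embedded surface dual to $a$. This extends to a seminorm on real classes \cite{norm}.

\begin{definition}
A \emph{Thurston seminorm} on $\R^n$ is one of the form $x(\phi)=x_M(a_\phi)$, where $a_1,\dots,a_n\in H^1(M;\Z)$ and $a_\phi=\sum_i\phi_ia_i$. The lattice polytope with support function $x$ is a \emph{Thurston polytope}.
\end{definition}

\begin{theorem}[{\cite[Corollary 6.18]{gabai}}]\label{thm: gabai}
If a class in $H_2(M;\Z)$ or $H_2(M,\partial M;\Z)$ is represented by a map from a compact surface $S$, then it is represented by an embedded surface with $\chi_-\le\chi_-(S)$.
\end{theorem}

We use two more standard facts (see \cite{en} or \cite[Section 2]{cigna2}). The norm of a closed irreducible manifold is additive under cutting along incompressible tori. On a connected Seifert manifold it equals $|\ell|$, where $\ell$ is an integer-valued linear functional proportional to evaluation on the regular fibre.

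\begin{lemma}\label{lemma: closed}
If $x$ is a Thurston seminorm, then $2x$ is defined by a closed manifold whose components are irreducible with infinite fundamental group.
\end{lemma}
\begin{proof}
Cut $M$ along spheres and discs, and cap off boundary spheres, to get an irreducible manifold $M_0$ with incompressible boundary. A class on $M$ has the same norm as the class it induces on $M_0$. Indeed, surfaces can be surgered off the spheres and discs without increasing $\chi_-$, and two classes inducing the same class differ by a combination of these spheres and discs.

Now pull the classes back to $DM_0$. Doubling surfaces shows that norms at most double. Conversely, an incompressible surface in $DM_0$ can be isotoped to meet $\partial M_0$ in essential curves, and then each half is dual to the class on $M_0$. Finally, discard the components with finite fundamental group.
\end{proof}

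\begin{assumptions}\label{assumptions}
In Sections \ref{sec: unavoidable} and \ref{sec: carriers}, $M$ is a closed manifold as in Lemma \ref{lemma: closed}, so each sphere in $M$ bounds exactly one ball. The set $\Phi$ and the integers $R,\Lambda$ are as in the introduction, and $x(\phi)=x_M(a_\phi)$ is $(R,\Lambda)$-bounded.

A \emph{minimizer} for $\phi$ is a closed embedded $\pi_1$-injective surface $F\subset M$ without sphere components, dual to $a_\phi$, with $-\chi(F)=x(\phi)$.
\end{assumptions}

\begin{remark}\label{rem: singular}
If an open set $O\subset M$ contains a closed singular surface dual to $a_\phi$ with $\chi_-\le x(\phi)$, then $O$ contains a minimizer for $\phi$. To see this, apply Theorem \ref{thm: gabai} in a compact submanifold of $O$. Then discard spheres and tori that compress in $M$, which are null-homologous in $M$.
\end{remark}

\subsection{Sutured manifolds and $L^2$-Betti numbers}
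In this subsection and in Section \ref{sec: unavoidable}, $\mathcal H_i$ denotes reduced $L^2$-homology and $\beta_i$ its von Neumann dimension. Images of maps are always replaced by their closures. We use excision, Poincar\'e duality, the Euler characteristic formula and the weakly exact sequence of a triple \cite[Chapter 1]{luck}. The numbers $\beta_i(A,A')$ can be computed in the universal cover of any space in which $A$ is $\pi_1$-injective.

A compact connected irreducible $3$-manifold with infinite fundamental group has $\beta_1=-\chi$, and its other $L^2$-Betti numbers vanish \cite{ll}.

\begin{theorem}[{\cite[Theorem 1.1]{herrmann}}]\label{thm: herrmann}
Let $(Q,\gamma)$ be a connected irreducible sutured manifold with infinite fundamental group. If $\gamma$ and $R_\pm(\gamma)$ are incompressible, and $R_\pm(\gamma)$ are norm-minimizing in $H_2(Q,\gamma)$, then $\beta_i(Q,R_-(\gamma))=0$ for all $i$.
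\end{theorem}

We need a version that does not assume tautness. Let $Q$ be compact and irreducible, with each component a ball or of infinite fundamental group. Write $\partial Q=\partial_-\cup\partial_+$, where the two subsurfaces meet in their common boundary $\gamma$. A \emph{cut} is a properly embedded surface $G$ without sphere components, with $\partial G=\gamma$, that divides $Q$ into submanifolds $Q_\pm\supset\partial_\pm$ with $Q_-\cap Q_+=G$.

\begin{remark}\label{rem: level}
Suppose that every curve of $\gamma$ is essential in $Q$. Let $G'$ be an embedded surface without spheres, with $\partial G'=\gamma$, homologous to $\partial_-$ relative to $\gamma$. The $3$-chain between them has multiplicity $1$ along $\partial_-$ and $0$ along $\partial_+$. The frontier of its positive part is a cut made of components of $G'$. Since $G'$ has no discs, this cut has Euler characteristic at least $\chi(G')$. In particular, a cut of maximal Euler characteristic is norm-minimizing in $H_2(Q,N(\gamma))$, because superfluous boundary curves of a competitor can be capped with discs and annuli.
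\end{remark}

\begin{proposition}\label{prop: cut}
If $\partial_-$ has no sphere components, then there is a cut $G$ with
$$\chi(G)\ge\chi(\partial_-)+2\beta_2(Q,\partial_-).$$
\end{proposition}
\begin{proof}
Pushing $\partial_-$ inwards gives a cut, and every cut has $\chi\le|\gamma|$. Choose $G$ of maximal Euler characteristic, and then with fewest components. It is incompressible. Indeed, a compression gives a cut of larger Euler characteristic unless it turns a torus into a sphere, and in that case we can delete the sphere and everything in the ball it bounds. Thus $Q_\pm$ are irreducible and $\pi_1$-injective.

We claim that $\beta_2(Q_\pm,G)=0$. Granting this, duality gives $\beta_1(Q_-,\partial_-)=0$. Also $\beta_3(Q_-,\partial_-)=0$, since $\partial_-$ has no spheres. Therefore
$$\beta_2(Q,\partial_-)\le\beta_2(Q_-,\partial_-)+\beta_2(Q_+,G)\le\chi(Q_-,\partial_-)=\tfrac12\big(\chi(G)-\chi(\partial_-)\big),$$
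as required.

To prove the claim, let $(Q',\partial')$ be either of the pairs $(Q_\pm,\partial_\pm)$. Every component of $Q'$ meets $\partial'$, as otherwise its boundary could be deleted from $G$. Cut $Q'$ along discs until $\partial'$ is incompressible. This only removes $1$-handles, so $\beta_2(Q',G)$ is unchanged. No cut of $Q'$ between $G$ and $\partial'$ has larger Euler characteristic than $G$.

We treat each component separately, so let $Q'$ be connected. If $G$ is empty, then $\beta_2(Q')=0$. If $Q'$ is a ball, then $G$ consists of discs and the claim is clear. In the remaining case the curves of $\gamma$ are essential in $Q'$, since an inessential one would bound a disc in both $G$ and $\partial'$.

Let $Q''$ be the double of $Q'$ along $\partial'$. It is irreducible, it retracts to $Q'$ by folding, and its boundary is the union of $G$ and its mirror image. We show that this sutured manifold is taut. Take a cut $G''$ of $Q''$ of maximal Euler characteristic, which we may assume incompressible. Isotope it so that it lies in $Q'$ near $\gamma$ and its interior meets $\partial'$ in essential circles. Folding gives two incompressible surfaces in $Q'$ without disc components, joined along these circles. After an isotopy fixing their boundaries, their interiors meet in essential circles. Oriented cut-and-paste then gives an embedded surface in $Q'$ without spheres, homologous to $G$ relative to $\gamma$, of Euler characteristic $\chi(G'')$. Remark \ref{rem: level}, applied in $Q'$, gives $\chi(G'')\le\chi(G)$. Applied in $Q''$, it shows that $G$ and its mirror image are norm-minimizing.

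By Theorem \ref{thm: herrmann}, $\beta_2(Q'',G)=0$. Since $\beta_3(Q'',Q')=0$, the sequence of the triple $(Q'',Q',G)$ gives $\beta_2(Q',G)=0$.
\end{proof}

\subsection{Volume}\label{subsec: volume}
We normalise the simplicial volume $\|D\|$ of a closed $3$-manifold so that it is the total volume of the hyperbolic pieces of its geometric decomposition. It is additive under decomposition along spheres and incompressible tori, and a map $D\to D'$ of degree $d$ gives $\|D\|\ge|d|\,\|D'\|$ \cite{gromov,soma}. Its values form a well-ordered set, by the J\o rgensen--Thurston theorem \cite{notes}.

Perelman's work shows that a closed connected $D$ with $\|D\|>0$ has Yamabe invariant $-6\|D\|^{2/3}$ (see \cite[Section 93]{kl} and \cite{ail}). By H\"older's inequality, every Riemannian metric on a closed $3$-manifold therefore satisfies
\begin{equation}\label{eq: perelman}
\|D\|\le\int_D\max\big(0,-\Scal/6\big)^{3/2}.
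\end{equation}

\begin{theorem}[{\cite[Theorem 0.1]{chop}}]\label{thm: chop}
Let $\Xi$ be a subset of a complete hyperbolic $3$-manifold, and let $\Xi_1$ be its $1$-neighbourhood. There is a submanifold $U$ with smooth boundary such that $\Xi\subset U\subset\Xi_1$, $\area(\partial U)\le C_0\vol(\Xi_1)$, and the principal curvatures of $\partial U$ lie in $[-C_0,C_0]$. Here $C_0$ is absolute, and $U$ can be chosen invariant under the isometries preserving $\Xi$.
\end{theorem}

Finally, let $Y$ be compact and irreducible, with incompressible boundary and no ball components. A family $\mathcal A$ of $\pi_1$-injective annuli and tori cuts $Y$ into three kinds of pieces (see \cite{bonahon}, together with geometrization):
\begin{itemize}
\item Seifert manifolds, in which the annuli are vertical;
\item \emph{pages}, that is, $I$-bundles over surfaces of negative Euler characteristic, whose vertical boundary is their frontier;
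\item manifolds with a finite-volume hyperbolic metric and totally geodesic boundary, in which the annuli and tori become cusps.
\end{itemize}
Doubling gives a torus decomposition of $DY$ into Seifert and hyperbolic pieces. The reflection of $DY$ is an isometry on the hyperbolic ones.

\section{Unavoidable submanifolds}\label{sec: unavoidable}
In this section we find a small set of classes whose minimizers meet every part of $M$ that is needed by some class in $\Phi$. We keep Assumptions \ref{assumptions}.

\subsection{Systems of minimizers}
\begin{definition}
A \emph{system} is a union $Z=S_1\cup\dots\cup S_r$ of minimizers in general position such that, for all $i<j$, no component of $S_j\cap(S_1\cup\dots\cup S_i)$ lies in a disc of $S_j$. Its \emph{regions} are the components of its exterior $M-\inte N(Z)$.
\end{definition}

\begin{lemma}\label{lemma: system}
Let $Z=S_1\cup\dots\cup S_r$ be a system.
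\begin{enumerate}
\item Its exterior is irreducible and $\pi_1$-injective, and has $\chi_-\le\sum_j\chi_-(S_j)$. The same holds inside the exterior of any link disjoint from $Z$, provided that this link exterior is irreducible.
\item If an open set $O$ contains $Z$ and a minimizer for $\phi$, then it contains a minimizer $F$ for $\phi$ such that $Z\cup F$ is a system.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By definition, the pieces of $S_j$ outside $N(S_1\cup\dots\cup S_{j-1})$ are $\pi_1$-injective in $S_j$, hence in $M$. The exterior is obtained by cutting along these pieces in turn, so it is irreducible and $\pi_1$-injective. Cutting along a disc does not increase $\chi_-$. Cutting along another piece $A$ creates no ball, so it increases $\chi_-$ by $-\chi(A)$. For the pieces of $S_j$, these numbers add up to at most $\chi_-(S_j)$.

(2) Start with a minimizer $F\subset O$. We arrange the condition for $Z'=S_1\cup\dots\cup S_i$, with $i=1,\dots,r$ in turn. As in (1), $O-N(Z')$ is $\pi_1$-injective in $O$. If a component of $F\cap Z'$ lies in a disc of $F$, the loop theorem therefore gives a compressing disc for $F-N(Z')$ in $O-N(Z')$. Its boundary bounds a disc $\delta\subset F$ that meets $Z'$. Replace $\delta$ by the compressing disc. The new surface is homotopic to $F$ in $M$, and its intersection with $Z'$ has fewer components. The conditions for smaller $i$ imply that $\delta$ misses $S_1\cup\dots\cup S_{i-1}$, so they are preserved.
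\end{proof}

\subsection{Barriers}
Fix a system $Z$ whose first $n$ surfaces are minimizers for $e_1,\dots,e_n$, and let $Z_0$ be their union. Every $a_\phi$ vanishes on $M-Z_0$. Let $K=N(Z)$. We drill a link that keeps small surfaces inside $K$. This is an elementary variant of the use of complicated gluing maps as barriers, as in \cite{lackenby}.

\begin{lemma}\label{lemma: barrier}
There is a link $L\subset M-K$ with irreducible exterior such that the following hold for every compact $3$-dimensional submanifold $W\subset M$ with $\partial W\subset\inte K$.
\begin{enumerate}
\item If a curve in $\partial W$ bounds a properly embedded disc in $W-L$, then it bounds one in $W\cap\inte K$.
\item If $\phi\in\Phi$ has a minimizer disjoint from $W\cup L$, then it has one in $\inte K-W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Surfaces can be pushed off the regions that are balls, and components of a minimizer lying in closed regions can be discarded. We put no link in these regions. From every other region, remove tunnels along arcs to obtain a manifold $B$ with connected boundary $\Sigma$ of positive genus. Neither side of $\Sigma$ lies in a ball, since one carries the fundamental group of the region and the other contains a component of $Z$.

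Choose pants decompositions $\Pi,\Pi'$ of $\Sigma$ that consist of nonseparating curves and have no isotopy class in common. If $\Sigma$ is a torus, take two distinct slopes. We may assume that all these curves are rationally homologically nontrivial on both sides of $\Sigma$. Indeed, the two kernels are proper subspaces of $H_1(\Sigma;\Q)$. It is enough to apply a high power of the Dehn twist along a curve that lies in neither kernel and has nonzero algebraic intersection with each curve of $\Pi\cup\Pi'$.

Take $\Lambda+2$ parallel copies of $\Sigma$ inside $B$, called \emph{walls}. They cobound $\Lambda+1$ products, called \emph{layers}. Place $\Pi$ and $\Pi'$ alternately on the walls. Let $L$ be the union of these curves over all $B$.

Let $G$ be a surface disjoint from $L$, with $\partial G\subset\inte K$. Surger $G$ along discs in the walls until every curve of intersection with a wall is parallel to a component of $L$. None of these curves bounds a disc in $G$, since an innermost one would be null-homologous on one side of its wall. So, after the surgeries, disc and sphere components of $G$ miss the walls.

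A ball whose boundary misses the walls contains no wall, so it misses $L$. This proves irreducibility. A disc as in (1) that misses the walls can be isotoped out of the manifolds $B$ and then surgered off the tunnels. All these changes take place near regions that the disc meets, and those regions lie in $\inte W$. This proves (1).

For (2), apply the surgeries to the minimizer. Discard spheres and closed components inside layers, which are null-homologous in $M$. The walls cut the resulting surface $G$ into pieces with $\chi\le0$, and at most $\Lambda$ of them have $\chi<0$. Hence each $B$ has a layer in which all pieces are annuli. None of these annuli joins the two walls, by the choice of $\Pi$ and $\Pi'$. They are therefore boundary-parallel in the layer, and the layer contains a surface $\Sigma'$ isotopic to $\Sigma$ and disjoint from $G$.

Since $a_\phi$ vanishes on $B$, the part of $G$ beyond $\Sigma'$ is homologous to a multiple of the connected surface $\Sigma'$. It is thus null-homologous in $M$, and we discard it. Now move what remains into $\inte K$ as in (1). The changes take place near regions disjoint from $W$, and do not increase $\chi_-$. We conclude by Remark \ref{rem: singular}.
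\end{proof}

\subsection{A homological test}
Let $L$ be as above, with exterior $M_L$, and put $X=M_L-\inte N(Z_0)$. Let $\Gamma$ be the product of the fundamental groups of the components of $M_L$. We take all $L^2$-homology in the associated $\Gamma$-cover. By Lemma \ref{lemma: system},
\begin{equation}\label{eq: dimension}
\dim\mathcal H_1(X)=\chi_-(X)\le R.
\end{equation}

\begin{proposition}\label{prop: test}
Let $F$ be one of the surfaces of $Z$ after the first $n$, a minimizer for $\phi$. Let $W\subset M-N(Z_0)$ be a compact connected $3$-dimensional submanifold whose boundary lies in $\inte M_L$, is $\pi_1$-injective in $M_L$ and has no sphere components. Suppose that no minimizer for $\phi$ is disjoint from $W\cup L$.

Then there is a decomposition $X=X^+\cup X^-$ into submanifolds, with $X^+\cap X^-\subset F$, such that the images of $\mathcal H_1(W\cap X)$ in $\mathcal H_1(X,X^+)$ and in $\mathcal H_1(X,X^-)$ both have dimension at least $1$.
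\end{proposition}
\begin{proof}
The surface $F\cap X$ is $\pi_1$-injective and $X$ is irreducible. After an isotopy of $W$ supported in $\inte X$, the curves of $F\cap\partial W$ are therefore essential in $M_L$. Write $W'=W\cap X$, which is connected.

As $a_\phi$ vanishes on $X$, there is a locally constant function $h\colon X-F\to\Z$ that increases by one on crossing $F$ positively. For $k\in\Z$, let $X^+$ and $X^-$ be the closures of $\{h\ge k\}$ and $\{h<k\}$, and let $F^k=X^+\cap X^-$. Then $F\cap X$ is the disjoint union of the $F^k$. Let $d_k^\pm$ be the dimension of the image of $\mathcal H_1(W')$ in $\mathcal H_1(X,X^\pm)$. Suppose that $\min(d_k^+,d_k^-)<1$ for every $k$.

Fix $k$ such that $F^k$ meets $W'$. By symmetry, assume $d_k^+<1$. Let $P=X^+\cup W'$, let $Q$ be the closure of $X-P$, and put $\partial_-=Q\cap P$ and $\partial_+=Q\cap\partial X$. The manifold $Q$ is irreducible and $\pi_1$-injective, since it arises by cutting $X$ along $F^k$ and then along pieces of $\partial W$. The surface $\partial_-$ has no spheres and has the same boundary as $F^k$. Since $W'$ meets $\partial X$ only in tori, comparing $\partial P$ with $\partial X^+$ gives
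$$\chi(\partial_-)=\chi(F^k)+2\chi(P,X^+).$$

Every component of $W'\cap X^\pm$ contains a component of $W'\cap F^k$, so its fundamental group has infinite image in $\Gamma$. This has two consequences. First, $\mathcal H_1(W')$ has dense image in $\mathcal H_1(W',W'\cap X^+)=\mathcal H_1(P,X^+)$. Second, $\beta_3(P,X^+)=0$. The sequence of the triple $(X,P,X^+)$ now gives
$$\beta_2(Q,\partial_-)=\beta_2(X,P)\ge\beta_1(P,X^+)-d_k^+\ge-\chi(P,X^+)-d_k^+.$$
By Proposition \ref{prop: cut}, $Q$ has a cut $G^k$ with $\chi(G^k)\ge\chi(F^k)-2d_k^+$. The two Euler characteristics have the same parity, so $\chi(G^k)\ge\chi(F^k)$. The surface $G^k$ misses $W\cup L$, and $G^k-F^k$ is null-homologous in $M$.

Replace $F^k$ by $G^k$ for all such $k$. The result is a closed singular surface dual to $a_\phi$ and disjoint from $W\cup L$, with Euler characteristic at least $\chi(F)$. It has no sphere components. Indeed, each component either is a closed component of some $F^k$ or $G^k$, or contains a component of $F\cap Z_0$. In the latter case it contains a loop essential in $M$, by the definition of a system. Remark \ref{rem: singular} gives a minimizer disjoint from $W\cup L$, a contradiction.
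\end{proof}

\subsection{The covering theorem}
\begin{definition}
A \emph{carrier} is a compact $3$-dimensional submanifold $Y\subset M$ whose interior contains a minimizer for every $\phi\in\Phi$. Let $W\subset Y$ be a compact connected $3$-dimensional submanifold. It is \emph{unavoidable} if some $\phi\in\Phi$ has no minimizer in $\inte Y-W$, and such a $\phi$ is a \emph{witness} for $W$. It is \emph{elementary} if it lies in a ball or a solid torus contained in $\inte Y$.
\end{definition}

\begin{theorem}\label{thm: cover}
Let $Y$ be an irreducible carrier. For each $\phi\in\Phi$, let $O_\phi\subset\inte Y$ be an open set containing a minimizer for $\phi$, and write $O_\Psi=\bigcup_{\phi\in\Psi}O_\phi$. There is $\Psi\subset\Phi$ with $|\Psi|\le7R^4\Lambda$ such that every unavoidable submanifold disjoint from $O_\Psi$ is elementary.
\end{theorem}
\begin{proof}
Suppose not, and let $m=R^2+1$. We construct $m$ minimizers and $m$ submanifolds to which Proposition \ref{prop: test} applies, and then contradict \eqref{eq: dimension}.

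\medskip\noindent\emph{Step 1: the surfaces.} Let $\Psi_0=\{e_1,\dots,e_n\}$. Lemma \ref{lemma: system} gives a system $Z_0\subset O_{\Psi_0}$ of minimizers for these classes. Suppose that, for some $1\le j\le m$, we have a system $Z_{j-1}=Z_0\cup F_1\cup\dots\cup F_{j-1}$ inside $O_{\Psi_{j-1}}$, where $\Psi_{j-1}=\Psi_0\cup\{\phi_1,\dots,\phi_{j-1}\}$ and $F_i$ is a minimizer for $\phi_i\in\Phi$.

Set $\Theta=\Psi_{j-1}$, and let $\mathcal E$ be the exterior of a small neighbourhood of $Z_{j-1}$. We repeat the following operation, maintaining the inclusion $M-\inte\mathcal E\subset O_\Theta$.
\begin{quote}
Choose an unavoidable, non-elementary $W$ disjoint from $O_\Theta$, and let $E$ be the component of $\mathcal E$ containing it. If there are $\Theta'\subset\Phi$ with $|\Theta'|\le m$ and an essential disc of $E$ lying in $O_{\Theta\cup\Theta'}$, cut $\mathcal E$ along this disc and replace $\Theta$ by $\Theta\cup\Theta'$. Otherwise stop.
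\end{quote}
When we cut, $E$ is not a solid torus. Otherwise its boundary and a meridian disc would lie in $\inte Y$, so $E\subset\inte Y$ by irreducibility, and $W$ would be elementary. Hence each cut lowers $\chi_-(\mathcal E)$ by one. Initially $\chi_-(\mathcal E)\le R+(j-1)\Lambda\le m\Lambda$. So throughout the process
$$|\Theta|\le n+m+m^2\Lambda\le7R^4\Lambda.$$
Thus $W$ can always be chosen, and the process stops.

Let $\Theta_j$, $E_j$ and $W_j^0$ be the final values of $\Theta$, $E$ and $W$, and let $\phi_j$ be a witness for $W_j^0$. By Lemma \ref{lemma: system}, there is a minimizer $F_j$ for $\phi_j$ such that $Z_j=Z_{j-1}\cup F_j$ is a system in $O_{\Psi_j}$. The discs and the auxiliary classes are not passed on to the next stage.

\medskip\noindent\emph{Step 2: the submanifolds.} Choose $K=N(Z_m)\subset O_{\Psi_m}$, and let $L$ be given by Lemma \ref{lemma: barrier}. Fix $j$, and put $O=O_{\Theta_j\cup\Psi_m}$.

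The surface $\partial E_j$ is $\pi_1$-injective in $O$. Indeed, it is $\pi_1$-injective in $E_j\cap O$, by the loop theorem and the stopping rule applied to $\Theta'=\{\phi_1,\dots,\phi_m\}$. Moreover, $E_j\cap O$ is $\pi_1$-injective in $O$, since it arises by cutting $O$ along $\pi_1$-injective surfaces and discs.

Let $B_j$ be the region of $Z_{j-1}$ containing $E_j$, taken with respect to a neighbourhood so small that $\partial B_j\subset\inte K$ and $E_j\subset\inte B_j$. Cut $B_j$ along essential discs lying in $\inte K$ until none is left. We may regard these discs as a disjoint, properly embedded family $\mathcal D\subset B_j\cap\inte K$, transverse to $\partial E_j$.

Each curve of $\mathcal D\cap\partial E_j$ is null-homotopic in $O$, so it bounds a disc in $\partial E_j$. An innermost such disc and the corresponding subdisc of $\mathcal D$ form a sphere. By irreducibility, this sphere bounds a ball in $\inte Y\cap\inte B_j$. Pushing $\mathcal D$ across such balls makes it disjoint from $\partial E_j$, and hence from $E_j$. The inverse ambient isotopy is supported in $\inte Y\cap\inte B_j$, and moves $W_j^0$ into a component $W_j$ of $B_j$ cut along the original family $\mathcal D$. We have shown:
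\begin{itemize}
\item $W_j$ is connected and disjoint from $Z_{j-1}$, and $\partial W_j\subset\inte K$;
\item no essential disc of $W_j$ lies in $\inte K$;
\item $\phi_j$ has no minimizer in $\inte Y-W_j$.
\end{itemize}
Also, $W_j$ is not a ball, as it would then lie in $\inte Y$ and $W_j^0$ would be elementary. Since $W_j$ is irreducible, its boundary has no spheres.

By Lemma \ref{lemma: barrier}(1), $\partial W_j$ is $\pi_1$-injective in $W_j\cap M_L$. The latter is $\pi_1$-injective in $M_L$, by Lemma \ref{lemma: system}(1) and because the further cuts were along discs. By Lemma \ref{lemma: barrier}(2), no minimizer for $\phi_j$ is disjoint from $W_j\cup L$. Taking $N(Z_0)$ small enough to miss all the $W_j$, we can apply Proposition \ref{prop: test} to each pair $(F_j,W_j)$, with the same manifold $X$. Let $X=X_j^+\cup X_j^-$ be the resulting decompositions.

\medskip\noindent\emph{Step 3: the tensor product.} Let $\mathcal V=\mathcal H_1(X)$, let $\mathcal U_j\subset\mathcal V$ be the image of $\mathcal H_1(W_j\cap X)$, and let $p_j^\pm\colon\mathcal V\to\mathcal H_1(X,X_j^\pm)$ be the natural maps. Then $\dim p_j^\pm(\mathcal U_j)\ge1$. If $l>j$, the connected set $W_l\cap X$ misses $F_j$, so it lies in $X_j^+$ or in $X_j^-$. Hence one of $p_j^\pm$ vanishes on $\mathcal U_l$.

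Consider the Hilbert $(\Gamma\times\Gamma)$-module $\mathcal V\otimes\mathcal V$, and let $\mathcal T_j$ be the closed span of the submodules $\mathcal U_l\otimes\mathcal U_l$ with $j\le l\le m$. Dimension is multiplicative under tensor products. So $p_j^+\otimes p_j^-$ vanishes on $\mathcal T_{j+1}$, while its image on $\mathcal T_j$ has dimension at least $1$. Thus $\dim\mathcal T_j\ge\dim\mathcal T_{j+1}+1$, and by \eqref{eq: dimension}
$$m\le\dim\mathcal T_1\le(\dim\mathcal V)^2\le R^2,$$
a contradiction.
\end{proof}

\section{Carriers of small volume}\label{sec: carriers}
We now apply Theorem \ref{thm: cover} to a carrier of least volume. Two geometric facts are needed. Each minimizer can be confined to a set of small volume, and removing a set of large volume and small boundary lowers the simplicial volume.

\subsection{Two volume estimates}
\begin{lemma}\label{lemma: pleated}
Let $f\colon G\to H$ be a $1$-Lipschitz, $\pi_1$-injective map from a complete hyperbolic surface of finite area to a complete hyperbolic $3$-manifold. The $2$-neighbourhood of $f(G)$ has volume at most $C|\chi(G)|$.
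\end{lemma}
\begin{proof}
For $p\in G$, let $\iota(p)$ be the minimum of $1$ and the injectivity radius at $p$. The unit ball about $p$ has area at least $c\,\iota(p)$.

The ball of radius $4$ about $f(p)$ has volume at most $C\iota(p)$. This is clear if $\iota(p)=1$. Otherwise a nontrivial deck transformation moves a lift of $f(p)$ by at most $2\iota(p)$. It then moves each point of the lifted ball by at most $C\iota(p)$. So each such point has at least $c/\iota(p)$ translates in the concentric ball of radius $5$, which gives the bound.

Now sum over a maximal $2$-separated subset of $G$, and use $\area(G)=2\pi|\chi(G)|$.
\end{proof}

\begin{lemma}\label{lemma: drop}
There is an absolute constant $C_1\ge1$ with the following property. Let $D$ be a closed $3$-manifold cut by incompressible tori into Seifert and hyperbolic pieces, and let $H$ be the union of the hyperbolic pieces, with their complete metrics. Let $\Omega\subset H$ be a compact $3$-dimensional submanifold whose boundary has principal curvatures in $[-C_0,C_0]$. Then the double $D'$ of $D-\inte\Omega$ satisfies
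$$\tfrac12\|D'\|\le\vol(H)-\vol(\Omega)+C_1\area(\partial\Omega).$$
\end{lemma}
\begin{proof}
The Seifert pieces and the necks joining them to the cusps collapse with bounded curvature \cite{collapse}. So, for each $\epsilon>0$, there is a metric on $D$ that agrees with that of $H$ on a compact neighbourhood of $\Omega$, and for which the rest of $D$ contributes at most $\epsilon$ to the integral in \eqref{eq: perelman}.

Attach to $D-\inte\Omega$ a collar $\partial\Omega\times[0,1]$ with metric $dt^2+u(t)^2g_{\partial\Omega}$. Here $u$ is a fixed positive function with $u(0)=1$ and $u'(0)=-2C_0$, which is constant near $t=1$. By the Gauss equation, $g_{\partial\Omega}$ has uniformly bounded curvature. Hence the collar contributes at most $C_1\area(\partial\Omega)$ to the integral.

Along $t=0$ the metric has a corner. The mean curvature in the direction of increasing $t$ is at least $-2C_0$ before the corner, and equals $-4C_0$ after it. Since it decreases, \cite[Proposition 3.1]{miao} gives smoothings that are supported in arbitrarily thin neighbourhoods of the corner, converge uniformly, and have scalar curvature uniformly bounded below. Their contribution to the integral tends to zero. Double along $t=1$, apply \eqref{eq: perelman}, and let $\epsilon\to0$.
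\end{proof}

\subsection{The structure theorem}
\begin{theorem}\label{thm: carrier}
Under Assumptions \ref{assumptions}, there is a carrier $Y$ with $\|DY\|\le CR^4\Lambda^2$. It can be chosen irreducible, with incompressible boundary, with no ball components, and with at most $7R^4\Lambda^2$ pages.
\end{theorem}
\begin{proof}
The manifold $M$ is a carrier. By well-ordering, there is a carrier $Y$ that minimizes
$$\big(\|DY\|,\ \chi_-(\partial Y),\ b_0(\partial Y)+b_1(\partial Y)\big)$$
in the lexicographic order. Consider three operations: adding the ball of $M$ bounded by a reducing sphere of $Y$, cutting along an essential disc, and deleting a ball component. Each gives a carrier, since minimizers can be surgered off discs. Each lowers the complexity, by additivity of simplicial volume along spheres. So $Y$ is irreducible, with incompressible boundary and no ball components.

Decompose $Y$ along $\mathcal A$ as in Section \ref{subsec: volume}. Let $H$ be the union of the hyperbolic pieces of $DY$, so that $\|DY\|=\vol(H)$. Let $\tau$ be the reflection of $DY$. Choose $\tau$-invariant open cusp neighbourhoods in $H$ whose $1$-neighbourhood has total volume at most $1$. The \emph{core} of a page is the page minus a collar of its vertical boundary.

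\medskip\noindent\emph{The sets $O_\phi$.} Take a minimizer for $\phi$ in $\inte Y$ that meets $\mathcal A$ in essential curves. Its pieces are $\pi_1$-injective and have $\chi\le0$. At most $\Lambda$ pages contain a piece with $\chi<0$. In the other pages all pieces are annuli, and we homotope them off the cores. In the hyperbolic pieces, we homotope annuli and tori into the cusp neighbourhoods, and we homotope the remaining pieces to pleated surfaces, truncated inside the cusp neighbourhoods \cite[Chapter 8]{notes}. The pleated surfaces stay in $Y$ by convexity, and are $1$-Lipschitz images of finite-area hyperbolic surfaces.

Let $\Xi_\phi\subset H$ be the union of the cusp neighbourhoods with the open $1$-neighbourhoods of these pleated surfaces and of their mirror images. Obtain $O_\phi$ from $\inte Y$ by removing $H-\Xi_\phi$ and the cores of the pages that contain no piece with $\chi<0$. By Remark \ref{rem: singular}, $O_\phi$ contains a minimizer for $\phi$.

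Let $\Psi$ be given by Theorem \ref{thm: cover}. Let $W\subset Y$ be connected, non-elementary and disjoint from $O_\Psi$, with properly embedded frontier. Then $W$ is not unavoidable, so the closure $Y_W$ of $Y-W$ is a carrier. We will compare it with $Y$ as follows. Let $D'$ be the double of $DY-\inte(W\cup\tau W)$. It consists of four copies of $Y_W$, indexed by $(\Z/2)^2$. Sending each copy to one of the two halves of $DY_W$, according to its orientation, gives a map of degree two. Thus
\begin{equation}\label{eq: degree}
\|DY_W\|\le\tfrac12\|D'\|.
\end{equation}

\medskip\noindent\emph{The number of pages.} If there are more than $|\Psi|\Lambda$ pages, the core $W$ of one of them misses $O_\Psi$. It meets $\partial Y$, so it is not elementary. Here $W\cup\tau W$ is a Seifert piece, so $\|D'\|=2\|DY\|$, and \eqref{eq: degree} gives $\|DY_W\|\le\|DY\|$. The surface $\partial Y_W$ is obtained from $\partial Y$ by replacing an essential subsurface of negative Euler characteristic with annuli. So $\chi_-(\partial Y_W)<\chi_-(\partial Y)$, which contradicts the choice of $Y$.

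\medskip\noindent\emph{The volume.} Apply Theorem \ref{thm: chop} to the union of the cusp neighbourhoods and the sets $\Xi_\phi$, $\phi\in\Psi$. By Lemma \ref{lemma: pleated}, we get a $\tau$-invariant submanifold $U\subset H$ with
$$\vol(U)+C_1\area(\partial U)\le C(1+|\Psi|\Lambda)\le CR^4\Lambda^2.$$
Suppose that $\vol(H)$ exceeds the left-hand side. Then some component $\Omega$ of the compact manifold $H-\inte U$ satisfies
\begin{equation}\label{eq: folner}
\vol(\Omega)>C_1\area(\partial\Omega).
\end{equation}
The submanifold $W=(\Omega\cup\tau\Omega)\cap Y$ is connected and misses $O_\Psi$.

It is not elementary. Otherwise it would equal $\Omega$ or $\tau\Omega$, and $\pi_1(\Omega)$ would have cyclic image in the fundamental group of its hyperbolic piece. So $\Omega$ would lift to a quotient of $\mathbb H^3$ by a cyclic group. Such a group fixes a point at infinity. The gradient of the corresponding Busemann function descends to a unit vector field of divergence $2$. This gives $2\vol(\Omega)\le\area(\partial\Omega)$, contrary to \eqref{eq: folner}.

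Hence $Y_W$ is a carrier. Lemma \ref{lemma: drop}, applied to $\Omega\cup\tau\Omega$, together with \eqref{eq: degree} and \eqref{eq: folner}, gives $\|DY_W\|<\vol(H)=\|DY\|$. This contradicts the choice of $Y$.
\end{proof}

\section{Counting Thurston polytopes}\label{sec: counting}
\subsection{Hyperbolic pieces}
Infinitely many hyperbolic manifolds have volume at most $V$, once $V$ is large. However, surfaces of bounded complexity can be moved off very short geodesics, so only finitely many cases matter to us.

\begin{lemma}\label{lemma: family}
For $V,\Lambda\ge2$ there is a family $\mathcal F$ of at most $\exp\big(CV(\Lambda+\log V)\big)$ hyperbolic $3$-manifolds, each with volume and first Betti number at most $CV$, with the following property. Every hyperbolic $3$-manifold $H$ of volume at most $V$ contains a link whose complement $H'$ is homeomorphic to a member of $\mathcal F$, and
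$$x_H(a)\le x_{H'}(a|_{H'})\qquad\text{for all }a\in H^1(H;\Z),$$
with equality whenever $x_H(a)\le\Lambda$.
\end{lemma}
\begin{proof}
Fix a Margulis constant. Inside each Margulis tube of radius $r\ge3$, take the concentric tube of radius $r-1$. Remove these tubes, and the parts of the cusps at depth greater than $1$, to get a compact manifold $H_0$. There are at most $CV$ tubes. Call a removed tube \emph{wide} if its totally geodesic meridian disc has area greater than $8\pi\Lambda$. The meridians of the other tubes have length at most $C\Lambda$.

Let $H'$ be the complement of the cores of the wide tubes. It is hyperbolic, being the complement of a geodesic link \cite{kojima}. It is a Dehn filling of the thick part of $H$, which can be triangulated with at most $CV$ tetrahedra \cite{notes,kr}. So $\vol(H')\le CV$.

\medskip\noindent\emph{The number of possibilities.} On $H_0$ the injectivity radius of $H$ is uniformly bounded below. The boundary of $H_0$ is concave and has a collar of width $1$. So there is an absolute $\eta>0$ such that, in the path metric of $H_0$, loops of length at most $9\eta$ are null-homotopic and balls of radius $\eta/2$ have volume at least $c$.

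Choose a maximal $\eta$-separated set, join its points when their distance is at most $3\eta$, and fill in all triangles. This complex has at most $CV$ vertices and bounded degree. Replacing the vertices of finely subdivided loops and discs by nearest points of the set shows that it has the same fundamental group as $H_0$, componentwise. It also shows that a loop of length $\lambda$ is represented by a path of at most $C(\lambda+1)$ edges.

We obtain the fundamental groups of $H'$ by attaching at most $CV$ discs along paths of at most $C\Lambda$ edges. There are at most $\exp\big(CV(\Lambda+\log V)\big)$ such complexes, and each has $b_1\le CV$. By Mostow--Prasad rigidity, the complex determines $H'$.

\medskip\noindent\emph{The norms.} The class $a|_{H'}$ vanishes on the meridians. So a surface dual to it can be completed in the wide tubes by discs and annuli. This proves the inequality.

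Suppose that $x_H(a)\le\Lambda$. Pleat a norm-minimizing surface and smooth the result. We get a map $f\colon G\to H$ of area at most $8\pi\Lambda$, transverse to the boundary of each wide tube $T$. In cylindrical coordinates on $T$, the form $\sinh r\,dr\wedge d\theta$ is well defined, closed and of norm one, and it restricts to zero on $\partial T$. Let $G_0$ be a component of $f^{-1}(T)$. The integral of this form over $G_0$ is the class of $G_0$ in $H_2(T,\partial T)\cong\Z$ times the area of the meridian disc. Since $T$ is wide, that class is zero.

Hence $f(\partial G_0)$ is null-homologous in the torus $\partial T$, and $f|_{\partial G_0}$ extends to a map $G_0\to\partial T$. Replacing $f|_{G_0}$ by this map does not change the homology class of $f$. In this way we move $G$ into $H'$, and Theorem \ref{thm: gabai} gives $x_{H'}(a|_{H'})\le x_H(a)$.
\end{proof}

\begin{theorem}[\cite{lt}]\label{thm: lt}
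There are constants $c_1,c_2$ such that a connected orientable hyperbolic $3$-manifold of finite volume $V$ contains at most $(c_1V)^{c_2k}$ properly embedded orientable essential surfaces with $\chi\ge-k$, up to isotopy.
\end{theorem}

\subsection{Counting norms}
\begin{theorem}\label{thm: count}
Let $\Phi\subset\Z^n$ be a finite set containing $e_1,\dots,e_n$, and let $\max(2,n)\le R\le\Lambda$ be integers. The $(R,\Lambda)$-bounded Thurston seminorms on $\R^n$ have at most $\exp\big(CR^4\Lambda^3\log(\Lambda|\Phi|)\big)$ distinct restrictions to $\Phi$.
\end{theorem}
\begin{proof}
After doubling $x$, $R$ and $\Lambda$, Lemma \ref{lemma: closed} lets us work under Assumptions \ref{assumptions}. Take $Y$ from Theorem \ref{thm: carrier}, and let $V=CR^4\Lambda^2$ bound both $\|DY\|$ and the number of pages. For each $\phi\in\Phi$, choose a minimizer $F_\phi\subset\inte Y$, and let $b_\phi\in H^1(DY;\Z)$ be its dual class.

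Let $H$ be the hyperbolic part of $DY$, and take $H'\in\mathcal F$ from Lemma \ref{lemma: family}. Let $\ell_1,\dots,\ell_s$ be those functionals of the Seifert pieces of $DY$ that are nonzero on some $b_\phi$. At most $V$ of them come from pages. For any other Seifert piece, the fibre lies in $Y$ or in its mirror image, so the value of $b_\phi$ on it is linear in $\phi$. The functional is then nonzero on some $b_{e_i}$, and by additivity of the norm there are at most $R$ such pieces. Thus $s\le V+R$.

On $\mathcal L=H^1(H';\Z)\oplus\Z^s$, let $y$ be the sum of $x_{H'}$ and the $\ell^1$-norm. Put
$$z_\phi=\big(b_\phi|_{H'},\ \ell_1(b_\phi),\dots,\ell_s(b_\phi)\big)\in\mathcal L,$$
and let $\mathcal S$ be the rational span of the vectors $(\phi,z_\phi)$. We claim that
\begin{equation}\label{eq: decode}
x(\psi)=\min\{y(z):(\psi,z)\in\mathcal S\}\qquad\text{for all }\psi\in\Phi.
\end{equation}
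By additivity and the equality in Lemma \ref{lemma: family}, we have $y(z_\psi)=x_{DY}(b_\psi)\le x(\psi)$. Conversely, let $(\psi,z)=\sum_\phi\lambda_\phi(\phi,z_\phi)$ and $b=\sum_\phi\lambda_\phi b_\phi$. The folding map $DY\to Y\subset M$ sends the dual of $b$ to the dual of $a_\psi$. So Theorem \ref{thm: gabai} and the inequality in Lemma \ref{lemma: family} give $x(\psi)\le x_{DY}(b)\le y(z)$. This proves \eqref{eq: decode}.

It remains to count the triples $(H',s,\mathcal S)$. Fix $H'$ and $s$. A vector $z\in\mathcal L$ with $y(z)\le\Lambda$ is a sum of signed basis vectors of $\Z^s$ and of classes of connected essential surfaces in $H'$. Give these the weights $1$ and $|\chi|$ respectively, so that the total weight is at most $\Lambda$. By Theorem \ref{thm: lt}, there are at most $V^{Ck}$ possible summands of weight $k$. Hence there are at most $V^{C\Lambda}$ such vectors $z$.

The space $\mathcal S$ has dimension at most $n+b_1(H')+s\le CV$, so it is spanned by at most $CV$ of the vectors $(\phi,z_\phi)$. This leaves at most $(|\Phi|V^{C\Lambda})^{CV}$ choices for $\mathcal S$. Multiply by the number of choices for $H'$ and $s$, and use $\log V\le C\log\Lambda$.
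\end{proof}

\subsection{The main theorem}
\begin{theorem}\label{thm: main}
Let $n\ge 13$. There are $c_n,C_n>0$ such that, for all large $\rho$:
\begin{enumerate}
\item $B_\rho$ contains at most $\exp(C_n\rho^{3n/4+1}\log\rho)$ Thurston polytopes of dimension $n$, and at least $\exp(c_n\rho^{n-2})$ admissible polytopes of each parity.
\item Among the admissible polytopes $P\subset B_\rho$ of a given parity, the proportion for which $kP$ is a Thurston polytope for some integer $1\le k\le\rho^{(2n-25)/14}$ is at most $\exp(-c_n\rho^{n-2})$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix a coset of $2\Z^n$. It has at least $c_n\rho^n$ points in $B_\rho-B_{\rho/2}$, and their squared lengths take at most $\rho^2$ values. So one sphere centred at the origin contains at least $c_n\rho^{n-2}$ of them. Choose any symmetric subset of the points on this sphere, add all the points of the coset in $B_{\rho/4}$, and take the convex hull. Different subsets give different admissible polytopes. This proves the lower bound in (1).

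For the upper bounds, let $P\subset B_\rho$ be an $n$-dimensional symmetric lattice polytope. Fix $1\le T\le\rho^n$, and put $\Phi=\Z^n\cap B_T$. A facet of $P$ with primitive integral normal $\phi$ has $(n-1)$-volume at least $|\phi|/(n-1)!$. The boundary of $P$ has $(n-1)$-volume at most that of $\partial B_\rho$. Hence at most $C_n\rho^{n-1}/T$ facets have their primitive normal outside $\Phi$. The hyperplane of each is specified by $n$ lattice points of $B_\rho$. These hyperplanes, together with the values of the support function on $\Phi$, determine $P$.

Fix an integer $1\le k\le\rho^n$. The support function of $kP$ is $(R,\Lambda)$-bounded, with $R=\lceil nk\rho\rceil$ and $\Lambda=\lceil nk\rho T\rceil$. By Theorem \ref{thm: count}, the number of $P$ for which $kP$ is a Thurston polytope is at most
\begin{equation}\label{eq: total}
\exp\Big(C_n\big(k^7\rho^7T^3+\rho^{n-1}T^{-1}\big)\log\rho\Big).
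\end{equation}
Taking $k=1$ and $T=\rho^{(n-8)/4}$ completes the proof of (1).

For (2), take $T=\rho^{9/8}$. If $k\le\rho^{(2n-25)/14}$, both terms in \eqref{eq: total} are at most $\rho^{n-17/8}$. Sum over $k$, divide by the lower bound in (1), and decrease $c_n$.
\end{proof}

\begin{remark}\label{rem: large}
For large $\rho$, the polytopes built in the first paragraph of the proof all contain $B_{\rho/5}$, and almost none of them is a Thurston polytope. Their support functions are at least $\rho/5$ on every nonzero integral vector.
\end{remark}

\begin{remark}
Theorem \ref{thm: lt} serves only to lower the dimension. Since $y\ge1$ on $\mathcal L-\{0\}$, a packing argument bounds the number of $z$ with $y(z)\le\Lambda$ by $(2\Lambda+1)^{CV}$. Using this instead replaces $R^4\Lambda^3$ by $R^8\Lambda^4$ in Theorem \ref{thm: count}. It still shows that almost no admissible polytope is a Thurston polytope when $n\ge19$.
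\end{remark}

Finally, we let the dimension grow and keep the coordinates small.

\begin{corollary}\label{cor: cube}
Let $S$ be a uniformly random nonempty symmetric subset of $\{\pm1\}^n$, and let $P$ be its convex hull. With probability tending to $1$ as $n\to\infty$, the polytope $kP$ is not a Thurston polytope for any integer $1\le k\le2^{n/8}$.
\end{corollary}
\begin{proof}
Let $\Phi=\{\pm1\}^n\cup\{e_1,\dots,e_n\}$. The support function of $kP$ is $(kn,kn)$-bounded. At $\phi\in\{\pm1\}^n$ it equals $kn$ exactly when $\phi\in S$, so its restriction to $\Phi$ determines $S$. Summing the bound of Theorem \ref{thm: count} over $k$, at most $\exp(Cn^82^{7n/8})$ sets $S$ give a Thurston polytope for some $k\le2^{n/8}$. The total number of sets is $2^{2^{n-1}}-1$.
\end{proof}

\end{document}
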